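\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsfonts,amssymb,mathtools,hyperref}
\numberwithin{equation}{section}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Kk}{\mathbb{K}}
\newcommand{\Ll}{\mathbb{L}}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ta}{\mathrm{T}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Ram}{\mathrm{Ram}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
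\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{setting}[thm]{Setting}

\begin{document}

\title[Divisors computing minimal log discrepancies]{Uniform boundedness of divisors computing minimal log discrepancies below one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Han's uniform boundedness conjecture in every dimension for minimal log discrepancies at most $1-\epsilon$. More precisely, such a minimal log discrepancy is computed by a divisor whose log discrepancy on the underlying variety is bounded in terms of the dimension, $\epsilon$, and a DCC set containing the coefficients. Nothing is assumed about the index, the multiplicity or the local volume of the germ. On varieties of bounded Gorenstein index with Cartier boundary components, we deduce the ACC for minimal log discrepancies in $[0,1]$ and the ACC for canonical thresholds, in all dimensions.
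\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are complex unless another ground field is named. We write $a(E,X,B)$ for the log discrepancy of a prime divisor $E$ over a pair $(X,B)$, and $a(E,X)$ when $B=0$. A germ $(X\ni x,B)$ is a pair together with a closed point.

\medskip

\noindent\textbf{Divisors computing minimal log discrepancies}. Log canonical thresholds of fixed dimension satisfy the ascending chain condition (ACC) \cite{HMX14}, and Liu, Meng and Xie have described how they approach their accumulation points \cite{LMX22}. Much less is known about minimal log discrepancies, for which the ACC is a conjecture of Shokurov closely tied to the termination of flips \cite{Sho88,Sho04}. One obstacle is the lack of control on the divisors that compute them.

\begin{defn}
The \emph{minimal log discrepancy} (mld) of an lc germ $(X\ni x,B)$ is
$$\mld(X\ni x,B):=\min\{a(E,X,B)\mid E\text{ has center }x\}.$$
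A divisor attaining the minimum is said to \emph{compute} the mld.
\end{defn}

The following conjecture is the first application proposed in \cite{LMX22}.

\begin{conj}[{Han, cf.\ \cite[Conjecture 7.2]{HLL22}}]\label{conj: han}
Let $d$ be a positive integer and $\Gamma\subset[0,1]$ a DCC set. There is a number $l$ such that the mld of every $d$-dimensional lc germ $(X\ni x,B)$, with $K_X$ $\Qq$-Cartier and with coefficients in $\Gamma$, is computed by a divisor $E$ with $a(E,X)\le l$.
\end{conj}

The version for a fixed germ is due to Musta\c{t}\u{a} and Nakamura, who proved it for surfaces and for monomial ideals \cite{MN18}. The conjecture is known for surfaces \cite{HL23}, for terminal threefolds when the mld is at least $1$ \cite{HLL22}, and for smooth threefolds \cite{Kaw23}. Our main result holds in every dimension and on every germ.

\begin{thm}[\textbf{Main Theorem}]\label{thm: main}
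Let $d$ be a positive integer, $\epsilon$ a positive real number, and $\Gamma\subset[0,1]$ a DCC set. There is a number $l$, depending only on $d,\epsilon$ and $\Gamma$, with the following property. Let $(X\ni x,B)$ be an lc germ of dimension $d$ such that $K_X$ is $\Qq$-Cartier and the coefficients of $B$ lie in $\Gamma$. Assume that either
\begin{enumerate}
\item $\mld(X\ni x,B)\le 1-\epsilon$, or
\item $\mld(X\ni x,B)<1$ and $X$ is $\epsilon$-lc.
\end{enumerate}
Then $\mld(X\ni x,B)$ is computed by a divisor $E$ with $a(E,X)\le l$.
\end{thm}

Two examples explain the form of the statement.

\begin{ex}
On $\Cc^2$, let $B=(y_1=0)+\frac12(y_2=0)$. For each $k$, the weighted blow-up with weights $(k,1)$ computes the mld $\frac12$ and has log discrepancy $k+1$ over $\Cc^2$. Thus $E$ has to be chosen.
\end{ex}

\begin{ex}
Let $q\ge3$ be odd and $B=(\frac12+\frac1q)(y_1^2+y_2^q=0)$. The mld is $0$, and the only divisor computing it has log discrepancy $q+2$ over $\Cc^2$. Thus the DCC cannot be replaced by a positive lower bound on the coefficients.
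\end{ex}

A first consequence is that an mld at most $1-\epsilon$ depends only on jets of the boundary, whose order is independent of the germ.

\begin{thm}\label{thm: adic}
Given $d,\epsilon$ and $\Gamma$ as above, there is an integer $l$ with the following property. Let $(X\ni x,\sum b_j\Div f_j)$ and $(X\ni x,\sum b_j\Div f'_j)$ be lc germs of dimension $d$, where $b_j\in\Gamma$, $f_j,f_j'\in\Oo_{X,x}$ and $f_j-f_j'\in\mathfrak m_x^l$. If one of the two mlds is at most $1-\epsilon$, then they are equal.
\end{thm}

\noindent\textbf{The ACC for minimal log discrepancies}. Let $\mathcal P(d,r,\Gamma)$ be the class of $d$-dimensional lc pairs $(X,B)$ such that $rK_X$ is Cartier and $B=\sum b_jB_j$, with $b_j\in\Gamma$ and $B_j$ effective Cartier divisors. Nakamura proved the ACC for mlds in this class when $\Gamma$ is finite \cite{Nak16}. We obtain it for DCC sets in the interval $[0,1]$.

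\begin{thm}\label{thm: acc mld}
For any positive integers $d,r$ and any DCC set $\Gamma\subset[0,1]$, the set
$$\{\mld(X\ni x,B)\mid (X,B)\in\mathcal P(d,r,\Gamma)\}\cap[0,1]$$
satisfies the ACC.
\end{thm}

\noindent\textbf{Canonical thresholds}. For an effective Cartier divisor $D$, let $\ct(X,B;D)$ be the supremum of the $c\geq 0$ such that $(X,B+cD)$ is canonical. Let $a\text{-}\lct(X\ni x,B;D)$ be the supremum of the $c\geq 0$ such that $(X\ni x,B+cD)$ is lc with mld at least $a$. The ACC for canonical thresholds is known in dimension three \cite{Ste11,Che22,HLL22}.

\begin{thm}\label{thm: acc ct}
Fix $d,r$, a DCC set $\Gamma\subset[0,1]$, and $a\in[0,1]$. As $(X,B)$ ranges over $\mathcal P(d,r,\Gamma)$ and $D$ over effective Cartier divisors, the thresholds $\ct(X,B;D)$ and $a\text{-}\lct(X\ni x,B;D)$ satisfy the ACC. In particular, canonical thresholds of hypersurfaces in Gorenstein varieties of any fixed dimension satisfy the ACC.
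\end{thm}

\noindent\textbf{Idea of the proof}. We choose an extremal divisor computing the mld and suppose that its Seshadri constant $1/M$ tends to zero along a sequence of germs. Functions of order $O(M)$ then have a limit, which defines a projective variety $Z$ over a field of Laurent series (Section \ref{sec: limit}). A computation on surfaces (Section \ref{sec: functions}) and an extension theorem (Section \ref{sec: extension}) show that $\dim Z>0$. The extension theorem also shows that $Z$ is birational to a log Calabi--Yau pair with a boundary component of coefficient one. After a minimal model program, this component meets our divisor. Blowing up the intersections gives further divisors computing the mld, which contradicts extremality (Section \ref{sec: bounded}).

Several ingredients adapt known ideas. Ultraproducts were applied to thresholds by de Fernex and Musta\c{t}\u{a} \cite{dFM09}. The construction of $Z$ uses the differentiation argument of \cite{EKL95}, and is modeled on the fibrations attached to gaps between successive minima \cite{AI20} and on the use of covering families in \cite{HMX14,Bir19}. A separation of scales also underlies \cite{OAI26}. Lemma \ref{lem: diagonal} is a filtered form of the restriction to the diagonal in \cite{DEL00,Eis10}. Proposition \ref{prop: transfer} corrects an almost multiplicative map, in the spirit of \cite{Joh88}. The iterated extension in Section \ref{sec: bounded} follows Siu and P\u{a}un \cite{Siu98,Pau07}, and the closed subgroup of a torus used there comes from the toric case \cite{Bor97}.

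\medskip

\noindent\textbf{Further discussions}. We do not prove Conjecture \ref{conj: han} for mlds at least $1$. The inequality $\mld<1$ is used both to extract the divisor and in the last minimal model program. We also do not prove the ACC when the index is unbounded: Theorem \ref{thm: main} allows unbounded index, but Nakamura's discreteness theorem does not.

\section{Preliminaries}

Our terminology is that of \cite{KM98,BCHM10}.

\subsection{Valuations}
An \emph{integral valuation} is a positive integer multiple of some $\ord_E$. Log discrepancies extend to quasi-monomial valuations by linearity. For a rational top form $\varpi$ we put $a(E,\varpi):=1+\ord_E\varpi$, so that $a(u,X,B)=a(u,\varpi)-u(\Div_X\varpi+B)$.

Call a derivation of a valued field \emph{integral} if it does not decrease the valuation. If $u$ is quasi-monomial, then
\begin{equation}\label{eq: derivations}
a(u,\varpi)=\min u(\varpi(\xi_1,\dots,\xi_n)),
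\end{equation}
where the $\xi_j$ range over the integral derivations of the completed function field, or of any finite extension of it. Indeed, write $\varpi=\phi\bigwedge ds_j/s_j$ in monomial coordinates for $u$. Then $a(u,\varpi)=u(\phi)$, the derivations $s_j\partial/\partial s_j$ are integral, and they stay so in finite extensions because the residue characteristic is zero.

We also use that a divisorial valuation over $X\times T$ restricts to a divisorial or trivial valuation over $X$, and that the log discrepancy does not increase when $T$ carries an lc boundary.

\subsection{Known theorems}
The first result is used only for case (2) of Theorem \ref{thm: main}, and the second only in Section \ref{sec: acc}.

\begin{thm}[{\cite[Theorem 1]{OAI26}}]\label{thm: cartier}
For any $d$ and $\epsilon>0$ there is $\tau>0$ with the following property. Let $(Y,C)$ be an $\epsilon$-lc pair of dimension $d$ with rational coefficients, and $\pi:Y\to X$ a Fano type contraction with $\dim X>0$ and $-(K_Y+C)$ nef over $X$. Near any closed point $x\in X$ there is an effective Cartier divisor $D\ni x$ such that $(Y,C+\tau\pi^*D)$ is lc.
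\end{thm}

\begin{thm}[{\cite[Theorem 1.2]{Nak16}}]\label{thm: nakamura}
If $\Gamma$ is finite, the log discrepancies $a(E,X,B)$ with $(X,B)\in\mathcal P(d,r,\Gamma)$ have no accumulation point in $\Rr$.
\end{thm}

\subsection{Ultraproducts}
When arguing with a sequence of examples, we fix a non-principal ultrafilter and suppress the index. An object given by a sequence is \emph{internal}, and a statement about it is required to hold for almost all indices. A number independent of the index is \emph{standard}. An internal real number is \emph{limited} if its absolute value has a standard bound. It then has a standard part $\st(\cdot)$, and it is \emph{infinitesimal} if that part is zero. Constants in $O(\cdot)$ are standard.

We use three familiar facts. If every member of an internal set of numbers has a standard lower bound, then the set has one. An internal set of positive unlimited numbers has an unlimited lower bound. An internal statement that holds for all small standard $\epsilon>0$ holds for some infinitesimal $\epsilon>0$.

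\subsection{The choice of a divisor}

\begin{setting}\label{setting}
The variety $X=\operatorname{Spec}R$ is klt of dimension $d\ge2$, the pair $(X,B)$ is lc, and $a:=\mld(X\ni x,B)<1$. We have $B=\sum b_jB_j$, where $0<b_j\le1$ and the $B_j$ are effective Weil divisors through $x$. The classes of $K_X$ and of the $B_j$ in $\operatorname{Cl}(X)$ are torsion.
\end{setting}

Let $\mathcal V$ be the set of integral valuations $w$ centered at $x$ with $a(w,X,B)=a$.

\begin{lem}\label{lem: choice}
There is $v=\ord_E\in\mathcal V$ with the following property. Let $0\neq g\in\mathfrak m_x$ satisfy $\Div g\ge\sum B_j$, let $\mathcal W\subset\mathcal V$, and let $f\in R$ satisfy $w(f)\ne v(f)$ for some $w\in\mathcal W$. Then there is $f'\in R$ with $v(f')\le\max\{v(f),v(g)\}$ such that $w(f')\ge v(f')$ for all $w\in\mathcal W$, with strict inequality for at least one $w$.
\end{lem}

\begin{proof}
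Put $\mathcal V_0=\mathcal V$. Among all $g$ as in the statement, let $h_0$ make $\min_{\mathcal V_0}w(g)$ smallest, and let $\mathcal V_1$ be the set where $w(h_0)$ is minimal. Its elements are primitive and $w(B)$ is bounded on it. So they have log discrepancy less than $1$ for a klt pair $(X,(1-c)B)$ with $0<c\ll1$, and $\mathcal V_1$ is finite.

As long as $|\mathcal V_j|>1$, choose $h_j\in R$ making $\min_{\mathcal V_j}w(h_j)$ smallest among the functions whose order is not constant on $\mathcal V_j$. Let $\mathcal V_{j+1}\subset\mathcal V_j$ be the set where $w(h_j)$ is minimal. The process ends with one valuation $v$. Given $\mathcal W$, take the largest $j$ with $\mathcal W\subset\mathcal V_j$ and put $f'=h_j$.
\end{proof}

\section{Functions of bounded order}\label{sec: functions}

Keep Setting \ref{setting}, and let $v=\ord_E$ be given by Lemma \ref{lem: choice}. By \cite[Corollary 1.4.3]{BCHM10} and passage to an ample model, there is a birational morphism $Y\to X$ whose only exceptional divisor is $E$, with $-E$ ample over $X$. Put $\mathfrak a_j=\{f\in R\mid v(f)\ge j\}$.

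Let $\cX=X\times\mathbb A^1_t$, and extend $v$ by $v(\sum f_jt^j)=\min(v(f_j)+j)$. For $\lambda\ge0$ define
$$S_\lambda:=\{f\in R[t^{\pm1}]\mid v(f)\ge0,\ \ord_tf\ge-\lambda\}.$$
For $r$ sufficiently divisible, let $\cY_0$ be the normalized blow-up of $\cX$ along $(\mathfrak a_r,t^r)$. On it $\Div t=E_0+D_0$, where $E_0$ is the exceptional divisor, $\ord_{E_0}=v$, and $D_0$ is ample over $\cX$. We have $S_\lambda=H^0(\lambda D_0)$.

For a valuation $u$ over $\cX$, put
$$\omega(u):=-u(D_0)=\min\{u(E)-u(t),0\}=u(S_r)/r=\lim_{\lambda\to\infty}u(S_\lambda)/\lambda .$$
Then $u(S_\lambda)\ge\lambda\omega(u)$, and every effective $\Rr$-Cartier divisor $G$ on $X$ satisfies
\begin{equation}\label{eq: effective}
u(G)-v(G)u(t)\ge v(G)\,\omega(u).
\end{equation}
Let $M$ be the least positive integer such that $MD_0|_{E_0}$ has Seshadri constant at least $1$ at a very general point.

\begin{thm}\label{thm: seshadri}
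Fix $d$, a DCC set $\Gamma$, and $\delta\in(0,1]$. If $b_j\in\Gamma$ for all $j$ and $(Y,\delta E)$ is lc, then $M$ is bounded in terms of $d,\Gamma$ and $\delta$.
\end{thm}

Until the proof is completed in Section \ref{sec: bounded}, we work with a sequence of counterexamples, so that $M$ is unlimited. The number of the $B_j$ is standard, since $\sum b_j\le d$ by \cite[18.22]{Kol92}. By the DCC, we have $0<\st b_j$ and $b_j\le\st b_j$.

\subsection{Coordinates}

\begin{lem}\label{lem: jets}
Every $\Qq$-Cartier Weil divisor $N$ on $X$ is linearly equivalent to an effective divisor $N'$ with $v(N')\le(d+2)M-a(v,X)$. In particular $a(v,X)\le(d+2)M$. Moreover, there are $f_1,\dots,f_d\in R$ with $1\le\mu_j:=v(f_j)\le(d+2)M$ such that the functions $z_j:=f_j/t^{\mu_j}$ are algebraically independent on $E_0$.
\end{lem}

\begin{proof}
Put $\lambda=(d+2)M$ and $c=a(v,X)+v(N)+1$. On a log resolution $\mathcal Q\to\cY_0$, let $K_{\mathcal Q}+\Theta$ be the pullback of $K_\cX-N+c\Div t-\lambda D_0$. The strict transform $\tilde E$ of $E_0$ has coefficient $1$ in $\Theta$, and $-(K_{\mathcal Q}+\Theta)\equiv\lambda D_0$ over $\cX$.

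By Kawamata--Viehweg vanishing, all sections of $\lceil\tilde E-\Theta\rceil|_{\tilde E}$ lift to $\mathcal Q$. They separate $1$-jets at a very general point, again by vanishing, because the Seshadri constant of $\lambda D_0$ there exceeds $d+1$. A lift has the form $\sum s_jt^{-j}$ with
$$\Div s_j+N\ge0,\qquad v(s_j)\ge j,\qquad j<\lambda-a(v,X)-v(N).$$
Only the terms with $v(s_j)=j$ contribute on $\tilde E$. Any one of them gives $N'$. For $N=0$, their restrictions generate a field of transcendence degree $d$.
\end{proof}

Put $\Omega=dz_1\wedge\dots\wedge dz_d\wedge dt/t$ and $\Ram=\Div(df_1\wedge\dots\wedge df_d)\ge0$. Since $a(v,\Omega)=0$, we have
\begin{equation}\label{eq: ram}
v(\Ram)+a(v,X)=\mu_1+\dots+\mu_d=:|\mu| .
\end{equation}
Also $v(B_j)=O(M)$, because $v(B)\le a(v,X)$. So Lemma \ref{lem: jets} gives $g_1\in\mathfrak m_x$ with $\Div g_1\ge\Ram+\sum B_j$ and $v(g_1)=O(M)$. Put
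$$g:=g_1^2/t^{2v(g_1)},\qquad M_1:=v(g_1)+d\max\mu_j=O(M).$$
Let $\partial_j=\partial/\partial z_j$, taken with $t$ fixed. These derivations are integral for $v$, and Cramer's rule gives
\begin{equation}\label{eq: gder}
g\,\partial_jS_\lambda\subset S_{\lambda+2M_1}.
\end{equation}

In the next lemma tensor products are over $\Cc[t]$, and $[f]:=f\otimes1-1\otimes f$.

\begin{lem}\label{lem: diagonal}
\begin{enumerate}
\item For integers $\lambda\ge M_1$, we have $t^3g\,S_{2\lambda-2M_1}\subset S_\lambda\cdot S_\lambda$.
\item There is $\Lambda\in S_{M_1}\otimes S_{M_1}$, restricting to $t^3g$ on the diagonal, such that for every $f\in S_\lambda$,
$$\Lambda\cdot[f]\in\sum_j[z_j]\cdot\big(S_{\lambda+M_1}\otimes S_{\lambda+M_1}\big).$$
\end{enumerate}
In particular, $(z,t):\cX\dashrightarrow\mathbb A^{d+1}$ is unramified, hence \'etale, where $tg_1\ne0$.
\end{lem}

\begin{proof}
On $X\times X\times\mathbb A^1$, consider the boundary $B\times X+X\times B+\Div t$, the $d$-th power of the fractional ideal $I=([z_1],\dots,[z_d])$, and the $\Qq$-ideal with order function $\lambda_0(\omega_1+\omega_2)$. Here $\omega_1,\omega_2$ are the copies of $\omega$ on the two factors. Take a log resolution which is the blow-up of the diagonal over its generic point, with exceptional divisor $G$ there, and let $\Theta$ be the crepant boundary of these data. Then $G$ has coefficient $1$. By vanishing, sections of $\lceil-\Theta_G\rceil$ lift to sections of $\lceil G-\Theta\rceil$, where $\Theta_G=(\Theta-G)|_G$.

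The divisor $G$ is birational to $\cX\times\mathbb P^{d-1}$. The residue along $G$ of $\Omega\wedge\bigwedge d[z_j]/[z_j]$ is the product of $\Omega$ and the toric form of $\mathbb P^{d-1}$. It follows that a divisor $P$ over $G$, restricting to $u$ on $\cX$, satisfies
$$a(P,G,\Theta_G)=a(P,\cX\times\mathbb P^{d-1},\Div t)-u(\Ram+2B)+|\mu|u(t)-2\lambda_0\omega(u).$$
The first term on the right is at least $u(B)$, and it is positive if $u(t)=0$. Apply \eqref{eq: effective} to $2\Div g_1-\Ram-B$, and use \eqref{eq: ram}. We get
$$u(tg)+a(P,G,\Theta_G)>(2v(g_1)-2\lambda_0)\,\omega(u).$$
So $tgf$ lifts for every $f\in S_{2\lambda_0-2v(g_1)}$.

A lift $F$ lies in $(R\otimes_\Cc R)[t^{\pm1}]$. Consider the four product valuations with value $1$ on $t$ whose restriction to each copy of $X$ is either $v$ or trivial. Their log discrepancies, before the ideals are added, are $2a,a,a,0$. So $t^2F$ has orders at least $0,-\lambda,-\lambda,-2\lambda$, where $\lambda=\lambda_0+d\max\mu_j$. In a basis of $R$ adapted to $\mathfrak a_1\supset\dots\supset\mathfrak a_\lambda$, these four inequalities give $t^2F\in S_\lambda\otimes S_\lambda$. This proves (1).

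For (2), take $\lambda_0=v(g_1)$, lift $tg$ to $F$, and put $\Lambda=t^2F$. Since $[f]$ vanishes along $G$, the product $F[f]$ lies in the multiplier ideal of the above data with $\lambda_0$ replaced by $\lambda_0+\lambda$. The ideal $I$ has $d$ generators, so the Skoda complex \cite[\S9.6.C]{Laz04} writes $F[f]=\sum[z_j]F_j$, with $F_j$ in the corresponding multiplier ideal for $I^{d-1}$. The same four valuations bound $F_j$.
\end{proof}

\subsection{Functions of order much smaller than \texorpdfstring{$M$}{M}}
We show that such functions cannot serve as coordinates, even up to a bounded power of $t$. Put $L=MD_0$.

\begin{defn}
An \emph{$\eta$-slice of dimension $e$} is a normal variety $\cY$ of dimension $e+1$ over an algebraically closed field $k\supset\Cc$, with a morphism to $\cY_0$ and a $\Qq$-divisor $\Theta$, satisfying the following. The pullbacks of $t$ and $L$ keep their names.
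\begin{enumerate}
\item $\Div t=\sum E_j+D'$ with $0\le D'\le\eta L$. The $E_j$, called the \emph{near components}, form a nonempty set of distinct prime divisors. They are proper over $k$ and dominate $E_0$. At their generic points, $\Omega^1_{\cY/\mathbb A^1_k}$ is generated by $\Omega^1_{\cY_0/\mathbb A^1}$.
\item $K_\cY+\Theta$ is $\Qq$-Cartier, $\Theta\ge-\eta L$, and $a(u,\cY,\Theta)\ge\delta u(t)$ for all divisorial $u$.
\item Through a very general point $p$ of each $E_j$ there is a curve $C\subset E_j$ with $L\cdot C\le2\mult_pC$.
\end{enumerate}
\end{defn}

The variety $\cY_0$, with $\Theta=0$, is a $(1/M)$-slice of dimension $d$. Indeed, (3) follows from the definition of $M$. Since $(Y,\delta E)$ is lc, we have $a(u|_X,X)\ge(a(v,X)-1+\delta)u(E_0)$. Hence
$$a(u,\cY_0)\ge a(u|_X,X)+u(t)-a(v,X)u(E_0)\ge\delta u(t).$$

\begin{lem}\label{lem: slice}
Suppose that the differentials of $S_{\epsilon M}$ generate a submodule containing $t^{m_0}\Omega^1_{\cY_0/\mathbb A^1}$ at the generic point of $E_0$. Suppose that there is an $\eta$-slice of dimension $e\ge1$, where $(m_0+1)\eta\le\epsilon<\delta/4$. Then $e\ge2$, and there is a $(6\epsilon/\delta^2)$-slice of dimension $e-1$.
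\end{lem}

\begin{proof}
Choose $f\in S_{\epsilon M}$ and a near component $E_1$ so that the order $m$ of the relative differential $df$ along $E_1$ is as small as possible. Then $m\le m_0$. Subtracting constants and dividing by $t$ repeatedly, we find $c\in k[t]$ such that $y:=(f-c)/t^m$ is regular along $E_1$ and non-constant on it. Put $\epsilon_1=2\epsilon/\delta$.

\medskip

\noindent\textbf{Step 1}. In this step we arrange that $\cY$ is an $\epsilon_1$-slice and that the polar divisor of $y$ is at most $\epsilon_1L$.

\smallskip

Only near components can violate this bound, and only if $m\ge1$. In that case let $\cY_1\to\cY$ be the normalized graph of $ty$. The function $ty$ restricts to $0$ on the near components along which $y$ is regular. On the others it restricts to $\infty$ or to a nonzero constant, because $d(ty)$ vanishes along them. So the two kinds are disjoint on $\cY_1$, and we delete the second kind.

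Let $F$ be an exceptional divisor of the graph. Its center has codimension two. Choose functions $\zeta_i$ that are regular at its generic point and give a transcendence basis of its function field. The form $\varpi=d(ty)\wedge dt/t\wedge\bigwedge d\zeta_i$ has $a(F,\varpi)=0$. On the other hand, $\varpi=t^{-m}df\wedge dt\wedge\bigwedge d\zeta_i$ is regular along the near components. Along a component of $D'$, its order is at least that of $f/t^m$. Thus $\Div\varpi+\Theta\ge-2\epsilon L$ near the center of $F$, and
$$\delta\ord_Ft\le a(F,\cY,\Theta)=-\ord_F(\Div\varpi+\Theta)\le2\epsilon\ord_FL .$$
Since $\ord_Fy=-\ord_Ft$, we may replace $(\cY,\Theta)$ by the resulting open subset of $\cY_1$ with the crepant boundary.

\medskip

\noindent\textbf{Step 2}. In this step we pass to a fiber of $y$.

\smallskip

Let $\mathcal G\to\cY$ be the normalized graph of $y$. Its exceptional divisors $F$ dominate $\mathbb P^1$ and have centers of codimension two. Localize at the generic point of such a center, and use Mumford's intersection numbers on the resulting surface, computing degrees on $F$ over the field of constants of its normalization.

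Write the pullback of $L$ as $L^{s}+L^{e}$, its strict and exceptional parts, and put $A=\sum a(F,\cY,\Theta)F$. Then $A\equiv K_{\mathcal G}+\Theta^s+\sum F$. We have $(K_{\mathcal G}+F)\cdot F\ge-2$ by adjunction, and $\epsilon_1L^s\cdot F\ge y^*(\infty)\cdot F\ge1$. Therefore
$$A\cdot F\ge-2-\epsilon_1L^s\cdot F\ge-3\epsilon_1L^s\cdot F=3\epsilon_1L^e\cdot F .$$
By the negativity lemma $A\le3\epsilon_1L^e$, and hence $\ord_Ft\le(3\epsilon_1/\delta)\ord_FL$.

Let $C\ni p$ be a curve as in (3). If $y|_C$ were non-constant, its degree would be at least $\mult_pC$ and at most $\epsilon_1L\cdot C<\mult_pC$. So $C$ lies in a fiber of $y$. As $y|_{E_1}$ is non-constant, this forces $e\ge2$. A component of the geometric generic fiber of $\mathcal G\to\mathbb P^1$ that meets $E_1$, with the crepant boundary, is the required slice.
\end{proof}

\begin{prop}\label{prop: small}
There is a standard $\epsilon>0$ such that the hypothesis of Lemma \ref{lem: slice} on $S_{\epsilon M}$ fails for every standard $m_0$.
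\end{prop}

\begin{proof}
Suppose not. Given an $\eta$-slice of dimension $e\geq 1$ with $\eta$ infinitesimal, the lemma shows that $e\ge2$ and gives $\eta'$-slices of dimension $e-1$ for all standard $\eta'>0$. Hence there is one with $\eta'$ infinitesimal. Starting from $\cY_0$, we reach $e=1$, a contradiction.
\end{proof}

\section{The limit variety}\label{sec: limit}

The completion of $\Cc(\cX)$ at $v$ is a Laurent series field in $t$ over a finite extension of $\Cc(z_1,\dots,z_d)$. Let $\kappa$ be the internal algebraic closure of this extension, and $\Ff$ the internal field of Laurent series over $\kappa$. The $\partial_j$ act on coefficients. An element of $\Ff$, or an analytic function over $\Ff$, is \emph{negligible} if its order is everywhere positive and unlimited. We write $\approx$ for equality up to a negligible term.

Let $\Kk=\kappa((t))$ be the ordinary Laurent series field, with standard exponents. An element $f\in\Ff$ whose order has a standard lower bound has a \emph{shadow} $\bar f\in\Kk$, obtained by forgetting the terms of unlimited order. These elements form a henselian local ring with residue field $\Kk$. So the shadow map has a section $\Kk\to\Ff$ over $\kappa(t)$. We fix one, and use it to regard objects of finite type over $\Kk$ or $\kappa[[t]]$ as internal objects.

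Put $S=\bigcup_kt^{-k}S_{kM}$, with $k$ standard. For standard $k>0$, let $\bar S_k$ be the union of the shadows of the $t^{-j}S_{kM}$ with $j$ standard. Let $\Ll\subset\Kk$ be the fraction field of the shadow of $S$. It is stable under the $\partial_j$ by \eqref{eq: gder}. We denote Taylor expansion by $\Ta(f)=\sum\partial^\alpha f\cdot\tau^\alpha/\alpha!$.

\subsection{Construction}

\begin{prop}\label{prop: leaves}
After renumbering the $z_j$, there are $e\in\{0,\dots,d\}$ and commuting derivations
$$D_l=\partial_l+\sum_{j>e}c_{lj}\partial_j\qquad(1\le l\le e,\ c_{lj}\in\Ll\cap\kappa[[t]]),$$
with field of constants $\Ll_0\subset\Ll$, having the following properties.
\begin{enumerate}
\item $\dim_{\Ll_0}\Ll_0\bar S_k=O(k^e)$, and $\Ll$ is a finite extension of the rational function field $\Ll_0(z_1,\dots,z_e)$.
\item Let $Z$ be a smooth projective $\Kk$-variety with function field $\operatorname{Frac}(\Kk\otimes_{\Ll_0}\Ll)$, and let $V_k\subset\Kk(Z)$ be the $\Kk$-span of $\bar S_k$. The zeros and poles of a nonzero element of $V_k$ have degree $O(k)$.
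\item Put $y=(\tau_{e+1},\dots,\tau_d)$, and let $\Ta_y$ be Taylor expansion in these variables only. For every standard $\mu$ there are $k$, $0\ne\Xi\in\bar S_k$, and finitely many $c_m\in\Ll_0$ with $\Xi c_m\in\bar S_k$, such that some $\Ll$-linear combinations $u_1,\dots,u_r$ of the $\Ta_y(c_m)$ lie in $(y)^{\mu k}$ and generate a $(y)$-primary ideal.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1}. In this step we choose a prime ideal $I\subset\Ll[[\tau]]$.

\smallskip

Let $U_k$ be the $\Ll$-span of $\Ta(\bar S_k)$ and let $\mathfrak n=(\tau)$. For a positive integer $\mu$, let $I_\mu$ be the ideal generated by all $U_k\cap\mathfrak n^{\mu k}$ with $k\geq 1$ an integer. These ideals decrease. So $\dim\Ll[[\tau]]/I_\mu$ takes a constant value $e$ for $\mu\ge\mu_0$. Let $I\supset I_{\mu_0}$ be a prime with $e$-dimensional quotient. It is a minimal prime of $I_\mu$ for all $\mu\ge\mu_0$.

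The derivations $\nabla_j=\partial_j-\partial/\partial\tau_j$ kill $\Ta(\Ll)$, so they preserve $U_k$. Up to sign they are the partial derivatives for the coefficient field $\Ta(\Ll)$. By the Jacobian criterion \cite[Theorem 30.10]{Mat86}, they compute the order along $I$. Hence
\begin{equation}\label{eq: EKL}
U_k\cap\mathfrak n^{\mu_0k+j}\subset I^{(j)} .
\end{equation}

\noindent\textbf{Step 2}. In this step we show that $H(k):=\dim U_k/(U_k\cap I)$ is $O(k^e)$.

\smallskip

For some $k_1$, choose $s_1,\dots,s_{d-e}\in U_{k_1}$ forming a system of parameters of the local ring at $I$. Suppose that they generate an ideal containing $I^{j}$ there. Multiply the monomials of degree at most $k$ in the $s_i$ by $H(k)$ elements of $U_k$ that are independent modulo $I$. Since the $s_i$ form a regular sequence, no nonzero combination of these products lies in $I^{(j(k+1))}$. By \eqref{eq: EKL}, every such combination has $\mathfrak n$-adic order $O(k)$. Thus $k^{d-e}H(k)=O(k^d)$.

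\medskip

\noindent\textbf{Step 3}. In this step we construct the $D_l$ and prove (1).

\smallskip

Let $\Ll'$ be the fraction field of $\Ll[[\tau]]/I$, and let $\theta:\Ll\to\Ll'$ be induced by $\Ta$. There are two maps $\Ll[[\tau]]\to\Ll'[[\tau']]$. The first is $\sigma(F)=F(\tau+\tau')$. The second, $\theta_*$, applies $\theta$ to coefficients. They agree on $\Ta(\Ll)$, so $\sigma(U_k)$ and $\theta_*(U_k)$ have the same $\Ll'$-span.

If $F\in U_k\cap\mathfrak n^{2\mu_0k}$, then $\sigma(F)$ has order at least $\mu_0k$ by \eqref{eq: EKL}. So it lies in the span of $\theta_*(U_k\cap\mathfrak n^{\mu_0k})$. Hence the radical of the ideal generated by $\theta_*(I)$ contains the ideal generated by $\sigma(I)$, whose quotient is regular of dimension $e$. The homomorphism $\theta_*$ is regular, so the quotient by $\theta_*(I)$ is reduced of dimension $e$. The two ideals are therefore equal.

It follows that $I$ defines a smooth formal subscheme, whose tangent space at the generic point is obtained by applying $\theta$ to the tangent space at the origin. Choose a maximal minor of least order for the latter, and renumber. This gives a basis $D_1,\dots,D_e$ of the stated form. Then $\Ll[[\tau]]/I=\Ll[[\tau_1,\dots,\tau_e]]$, and $\frac{\partial}{\partial\tau_l}\circ\theta=\theta\circ D_l$. So the $D_l$ commute and $\theta(f)=\sum D^\alpha f\cdot\tau^\alpha/\alpha!$.

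By the Wronskian criterion, elements of $\Ll$ are independent over $\Ll_0$ exactly when their images under $\theta$ are independent over $\Ll$. Thus $H(k)=\dim_{\Ll_0}\Ll_0\bar S_k$. The $z_1,\dots,z_e$ are algebraically independent over $\Ll_0$, so Step 2 bounds the degree of $\Ll$ over $\Ll_0(z_1,\dots,z_e)$. As a field of constants, $\Ll_0$ is algebraically closed in $\Ll$. The inclusion $\Ll\subset\Kk$ defines a $\Kk$-point $o$ on the base change of any $\Ll_0$-model of $\Ll$, and $\theta$ is Taylor expansion at $o$.

\medskip

\noindent\textbf{Step 4}. In this step we prove (2).

\smallskip

Let $f\in V_k$. Consider the monomials $f^iz_1^{\beta_1}\cdots z_e^{\beta_e}$ with $i\le N$ and $|\beta|\le Nk$. There are at least $N^{e+1}k^e/e!$ of them, in a space of dimension $O(N^ek^e)$. For a large $N$ independent of $k$, they satisfy a relation $\sum_{i\le N}p_i(z)f^i=0$. The zeros and poles of $f$ are bounded by those of the $p_i$.

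\medskip

\noindent\textbf{Step 5}. In this step we prove (3).

\smallskip

Make the change of variables $\tau_j\mapsto\Ta_y\theta(z_j)-z_j$, where $\Ta_y$ acts on coefficients. It takes $\Ta(f)$ to $\Ta_y\theta(f)$, since both sides are given by differential operators in $f$ and agree on polynomials in $z$. In the new variables, $I=(y)$.

Take $\mu'$ and then $k$ large. By \eqref{eq: EKL}, there are finitely many $s_i\in U_k\cap I^{\mu'k}$ such that $I$ is a minimal prime of $(s_i)$. Let $h_1,\dots,h_\rho\in\bar S_{2k}$ be a basis of $\Ll_0\bar S_{2k}$. Every $F\in U_{2k}$ is uniquely $\sum a_l(F)\Ta(h_l)$ with $a_l(F)\in\Ll[[y]]$. If $F\in I^j$, then $a_l(F)\in(y)^j$.

By (2), there are multi-indices $\alpha_m$ of size $O(k)$ with $\det(D^{\alpha_m}h_l)\ne0$. Choose $g_2\neq 0$ in the shadow of $S$ such that each $g_2D_l$ raises the index of $\bar S_\bullet$ by a bounded amount. There are $N$ and $k'$, both $O(k\rho)$, such that $g_2^N\det(D^{\alpha_m}h'_l)\in\bar S_{k'}$ for all $h'_1,\dots,h'_\rho\in\bar S_{2k}$. Put $\Xi=g_2^N\det(D^{\alpha_m}h_l)$. Each of these determinants is $\Xi c$, where $c\in\Ll_0$ is the determinant of the $h'_l$ in the basis $h_l$. By multilinearity, for any $F_1,\dots,F_\rho\in U_{2k}$, the series $\det(a_l(F_m))$ is an $\Ll$-linear combination of such $\Ta_y(c)$.

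Take $H(k)$ of the $F_m$ to be $s_i\Ta(h'_m)$, where $i$ is fixed and the $h'_m\in\bar S_k$ form a basis of $\Ll_0\bar S_k$. Take the others among the $\Ta(h_l)$. Let $u_1,\dots,u_r$ be all determinants so obtained. They have order at least $\mu'kH(k)$. Since $\rho=O(H(k))$, this is at least $\mu k'$ for large $\mu'$.

Finally, let $\mathfrak p\subsetneq(y)$ be a prime of $\Ll[[y]]$. Some $s_i$ is nonzero modulo $\mathfrak p$. The $\Ta(h'_m)$ are independent over $\Ll[[y]]/\mathfrak p$, because they are independent modulo $(y)$. So the first $H(k)$ rows are independent modulo $\mathfrak p$, and some $u_j$ is not in $\mathfrak p$.
\end{proof}

\begin{lem}\label{lem: poles}
There is a smooth affine $\Ll_0$-variety $Z^\circ$ with function field $\Ll$, on which $\bar g$ is a unit and all elements of all the $\bar S_k$ are regular.
\end{lem}

\begin{proof}
Start with a variety on which $z_1,\dots,z_e$ are \'etale coordinates and $\bar g,g_2$ are units. Suppose that $N$ prime divisors occur as poles. A general linear combination $f$ of the functions concerned has a pole along each of them. A general combination $\xi$ of the $g_2D_l$ is transversal to each of them. Then $\xi^mf\in\bar S_{O(m)}$ has polar divisor of degree at least $mN$. By Proposition \ref{prop: leaves}(2), $N$ is bounded. We remove these finitely many divisors.
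\end{proof}

The valuation of $\Ll\subset\Kk$ is divisorial over $\Ll_0$, since the $D_l$ are integral. Take a regular projective model over the completion of $\Ll_0$ on which it is a divisor, and base change to $\kappa[[t]]$. The section $o$ meets a single component $F_0$ of the special fiber, of multiplicity one.

By a \emph{model} we mean a regular projective $\kappa[[t]]$-scheme $\cZ$ birational over such a base change, with special fiber $\cZ_0$, generic fiber $Z$, and a reduced horizontal divisor $\Sigma$, such that $\Sigma+\cZ_0$ has simple normal crossings and $Z\setminus\Sigma$ is an open subset of $Z^\circ_\Kk$. We pass to higher models and enlarge $\Sigma$ when needed.

Points of Berkovich spaces over $\Ff$ are written as semivaluations with $u(t)=1$. For standard $N$, let $Z_N$ be the connected compact analytic domain $\{u(\Sigma)\le N\}$ of $Z_\Ff^{\mathrm{an}}$.

\subsection{Returning to the original germ}

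\begin{prop}\label{prop: transfer}
There are compatible injective internal homomorphisms of $\Cc[t^{\pm1}]$-algebras $p:R[t^{\pm1}]\to\Oo(Z_N)$ such that $p(f)\approx\bar f$ for $f\in S$. Here $\bar f$ is viewed as a function on $Z$. If $o\in Z_N$, then $p(f)(o)=f$ in $\Ff$.

Through $p$, each $u\in Z_N$ is centered at $x$ and satisfies $\omega(u)\ge-O(1)/M$.
\end{prop}

\begin{proof}
It suffices to construct $p$ on a connected affinoid $U\subset(Z^\circ_\Ff)^{\mathrm{an}}$ which contains a polydisc of standard radius about $o$, and on which the regular functions of $Z^\circ_\Kk$ have orders with standard lower bounds. Each $Z_N$ lies in such a $U$. Fix $\lambda=O(M)$ with $\lambda\ge3M_1$, and a standard $k$ with $kM\ge10\lambda$.

The coordinates of an element of $\bar S_k$ in a basis of $\Ll_0\bar S_k$ are fixed $\Ll$-linear combinations of finitely many of its derivatives. Lifting this formula gives an internal $\Cc[t^{\pm1}]$-linear map $q:R[t^{\pm1}]\to\Oo(U)$ with $q(f)\approx\bar f$ on $S_{kM}$. Thus $q$ is uniformly bounded on $S_{kM}$, and multiplicative up to uniformly negligible terms on the products that occur below.

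Let $A=(R[t^{\pm1}]\otimes_{\Cc[t^{\pm1}]}\Oo(U))/(z_j-q(z_j))_j$. Choose a standard $c$ such that $q(t^cS_\lambda)$ consists of power-bounded elements. Let $A^\circ\subset A$ be generated by $t^cS_\lambda$ and the power-bounded elements $\Oo(U)^\circ$. Let $\hat A^\circ$ be its $t$-adic completion, and put $\hat A=\hat A^\circ[1/t]$. Since $R\subset S_\lambda$, the ring $A$ maps to $\hat A$. Consider
$$\iota:=g\cdot(1\otimes q)(\Lambda)/q(t^3g^2)\in\hat A .$$
Multiply the identity of Lemma \ref{lem: diagonal}(2) by $g\otimes1$ and apply $1\otimes q$. By Lemma \ref{lem: diagonal}(1), the first factors $gS_{\lambda+M_1}$ lie in $t^{-2c-3}A^\circ$. So
$$\iota\cdot(f-q(f))\approx0\qquad(f\in S_\lambda).$$
Applying this to the first factors of $\iota$ gives $\iota^2\approx\iota$. Newton's method produces an idempotent $\iota'\approx\iota$. The map $\Oo(U)^\circ\to\iota'\hat A^\circ$ is surjective modulo $t$, hence surjective.

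On a smaller polydisc about $o$, the series $\Ta(f)$ converges after substituting $q(z_j)-z_j$ for $\tau_j$. For $f\in S$ its sum is $\approx\bar f$, as one sees from the Taylor coefficients at $o$. This defines a homomorphism from $\hat A$ to the functions on the polydisc, which sends $\iota'$ to $1$. Since $U$ is smooth and connected, $\Oo(U)\to\iota'\hat A$ is also injective.

We take for $p$ the map $R[t^{\pm1}]\to\iota'\hat A\cong\Oo(U)$. We may choose $q$ so that $q(z_j)$ is exactly the function $\bar z_j$. Then $p$ is given near $o$ by a series independent of $\lambda$ and $U$. This proves compatibility, the formula at $o$, and injectivity.

Let $u\in U$. The order of $p(R)$ at $u$ is bounded below, hence non-negative. For $f\in\mathfrak m_x$ we have $(f/t)^M\in S_M$, so $u(f)\ge1-O(1)/M>0$. Finally, iterating Lemma \ref{lem: diagonal}(1) gives
$$\omega(u)\ge\frac{u(S_{3M_1})-u(t^3g)}{M_1},$$
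and likewise with denominator $\lambda-2M_1$ for any larger $\lambda$. Taking $\lambda=2M_1+\max\{M,M_1\}$ gives the last assertion.
\end{proof}

Call a Weil divisor $G$ on $X$ \emph{bounded} if its class is torsion and $\pm G\le\Div g'$ for some $g'\in R$ with $v(g')=O(M)$. We use the same word for real combinations of a standard number of such divisors with limited coefficients. Thus $\Ram$, the $B_j$ and $B$ are bounded. By Lemma \ref{lem: jets}, every torsion class contains an effective bounded divisor.

\begin{lem}\label{lem: divisors}
Let $G$ be an internal $\Rr$-principal divisor on $X$ supported on $\Div g'$, where $v(g')=O(M)$. On a model depending only on $g'$, there is an internal $\Rr$-divisor $G_\cZ$, supported on $\Sigma\cup\cZ_0$ and numerically trivial over $\kappa[[t]]$, such that $u(G)=u(G_\cZ)$ on every $Z_N$. Its coefficient along $F_0$ is $v(G)$. It is integral if $G$ is principal. If $G$ is bounded, then $G_\cZ-v(G)\cZ_0$ has limited coefficients.
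\end{lem}

\begin{proof}
Take a model defined over the completion of $\Ll_0$ on which the shadow of $g'/t^{v(g')}$ is a unit off $\Sigma$. By linearity we may assume that $G=\Div h$ with $h\in R[1/g']^\times$. Then $p(h)$ is a unit on $Z_N$.

After a toroidal blow-up of $\cZ$, the domain $Z_N$ is the generic fiber of an open formal subscheme, on which $p(h)$ has a vertical divisor. This divisor has degree zero on every complete curve in the open subscheme. The curves contracted over $\cZ$ show that its support function is linear on each cone of $(\cZ,\Sigma+\cZ_0)$. So it is the pullback of a divisor $G_\cZ$. For $N\ge1$, the strict transforms of the components of $\cZ_0$ lie in the open subscheme, so $G_\cZ\equiv0$. Evaluation at $o$ gives the coefficient along $F_0$.

For the last assertion, apply \eqref{eq: effective} and the bound on $\omega$ to $\Div g'\pm G$.
\end{proof}

We write $G_Z$ for the restriction to $Z$. Among divisors supported on $\Sigma\cup\cZ_0$, numerical triviality is given by finitely many standard linear equations. So it is preserved by taking standard parts. By the negativity lemma, a numerically trivial divisor on a higher model descends to $\cZ$.

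\subsection{The tube and log discrepancies}
The map $\Ta_y:\Ff\to\Ff[[y]]$ converges on the open unit polydisc. The base change of $Z_N$ along it is the \emph{tube} $\mathcal T_N$. It maps to $X_\Ff^{\mathrm{an}}$ by $f\otimes c\mapsto c\cdot\Ta_yp(f)$.

By Proposition \ref{prop: leaves}(1), there are $\gamma_1,\dots,\gamma_{d-e}\in\Ll_0$ with $J:=\det(\partial_{e+j}\gamma_l)\ne0$. Put
$$\nu:=J(o)\,J^{-1}\,dz_1\wedge\dots\wedge dz_e\wedge dt/t,$$
a rational top form on $\cZ$ with $a(F_0,\nu)=0$. We enlarge $\Sigma$ so that $\nu$ is a generator off $\Sigma\cup\cZ_0$, and so that the $\gamma_l$ and $J$ are quotients of shadows whose denominators are units there.

Lift the $\gamma_l$ to rational functions on $\cX$. Their images under $p$ are constant up to negligible terms. Expressing $\Omega$ through $dz_1,\dots,dz_e$ and the $d\gamma_l$, we obtain
\begin{equation}\label{eq: tube}
\Omega|_{\mathcal T_N}\approx\pm\Ta_y(\nu)\wedge dy .
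\end{equation}
By Lemma \ref{lem: diagonal}, the map from the interior of the tube to $X_\Ff^{\mathrm{an}}$ is \'etale. In particular it is open \cite[Proposition 3.2.7]{Ber93}.

Define
$$\Delta:=-\Div\nu+(\Ram+B)_\cZ-|\mu|\,\cZ_0,\qquad\bar\Delta:=\st\Delta .$$
By \eqref{eq: ram} and Lemma \ref{lem: divisors}, $\Delta$ has limited coefficients, its coefficient along $F_0$ is $1-a$, and $K_\cZ+\Delta\equiv K_\cZ+\bar\Delta\equiv0$.

\begin{lem}\label{lem: discrepancy}
Let $F$ be a component of the special fiber of a model. Then $w_F:=\ord_F\circ p$ is an integral valuation of $\Cc(X)$ centered at $x$, and
$$a\le a(w_F,X,B)\le a(F,\cZ,\Delta).$$
In particular, $(\cZ,\bar\Delta)$ is sub-lc.
\end{lem}

\begin{proof}
The derivations $\partial_{e+1},\dots,\partial_d$ and $t\partial_t$ of $\Ff$ extend to integral derivations of the completed function field at $F$. Add a basis of the logarithmic derivations over $\Ff$. By the computation giving \eqref{eq: tube}, the value of $\Omega$ on these derivations has order $a(F,\nu)$.

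Logarithmic forms take integral values on integral derivations. Hence, on every sufficiently high log resolution of $\cX$, the monomial retraction $w'$ of $\ord_F\circ p$ has integer weights and $a(w',\Omega)\le a(F,\nu)$. This number increases by at least one whenever the retraction changes. So $\ord_F\circ p$ equals $w'$ on some resolution. Subtracting its value on $\Ram+B-|\mu|\Div t$ and restricting to $X$ gives the second inequality. The center is $x$ by Proposition \ref{prop: transfer}, which gives the first.
\end{proof}

\section{An extension theorem}\label{sec: extension}

A \emph{weight} is a formal sum $\psi=G+\sum r_j\mathfrak i_j$ whose order along every prime divisor of $X\times\mathbb G_m$ is non-negative. Here $G$ is a bounded divisor, the $r_j\ge0$ are standard, and each fractional ideal $\mathfrak i_j$ is generated by a standard number of elements of $S$ with nonzero shadows. For a prime divisor $P$ over $Z$, put
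$$\psi(P):=\ord_P(\st G_Z)+\sum r_j\ord_P\bar{\mathfrak i}_j,\qquad\alpha(P):=a(P,Z,\bar\Delta|_Z).$$

\begin{prop}\label{prop: extension}
Let $\psi$ be a weight, $N'$ an effective bounded Weil divisor, and $f\in\Kk(Z)^\times$. Assume that for every prime divisor $P$ over $Z$,
$$m(P):=\ord_Pf+\alpha(P)-\psi(P)-\ord_P(\st N'_Z)>0 .$$
\begin{enumerate}
\item The function $f$ is a $\Kk$-linear combination of shadows of elements of $S$ that vanish along $N'$.
\item If $G=N'=0$ and $\mathfrak i_j$ is generated by elements of $S_{k_jM}$, then $f\in V_k$ for every standard $k>\sum r_jk_j$.
\end{enumerate}
Moreover, $e\ge1$.
\end{prop}

\begin{proof}
\textbf{Step 1}. In this step we choose an auxiliary ideal and a compact part of the tube.

\smallskip

The function $m$ is the log discrepancy function of a sub-klt pair on a smooth model $Z$. So $m(P)\ge c\cdot a(P,Z)$ for some $c>0$. Apply Proposition \ref{prop: leaves}(3) with $\mu$ large to obtain $k_*,\Xi$ and $u_1,\dots,u_r$, and put $s=(d+2)/(\mu k_*)$. By Proposition \ref{prop: leaves}(2), $\ord_P\Xi\le O(k_*)\,a(P,Z)$. So for large $\mu$ we have $s\ord_P\Xi\le m(P)/2$ for all $P$, and $sk_*$ is as small as we like.

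Pass to a model on which the $\bar{\mathfrak i}_j$ are principal and all the data are supported on $\Sigma\cup\cZ_0$. Choose a standard $\rho_0>0$ such that, on the polydisc $\{u(y)\ge\rho_0\}$, the only common zero of the $u_l$ is the origin and the $\Ta_y(\gamma_l)$ are coordinates. For large standard integers $\rho$ and $N$, let
$$\mathcal B:=\{u\in\mathcal T_N\mid u(y)\ge\rho_0\},$$
and let $\xi\in\mathcal B$ be the Gauss point over $F_0$ with $\xi(y_j)=\rho$.

The products $\Xi u_l$ lift to $\kappa[t^{\pm1}]$-linear combinations of elements of $S_{k_*M}$, with coefficients whose orders have standard lower bounds. These lifts, and a lift of $t^{\mu k_*\rho}\Xi$, generate a fractional ideal $\mathfrak j$ on $\cX_\kappa$. On $\mathcal B$ we have
$$s\,u(\mathfrak j)=s\,u(\Xi)+\beta(u),\qquad\beta(u):=\min\{s\,u(u_1),\dots,s\,u(u_r),(d+2)\rho\}.$$

Write $f$ as a quotient of $\Kk$-linear combinations of shadows, with denominator a unit off $\Sigma$. For each scalar $c$ that occurs, approximate $\Ta_y(c)$ by a polynomial in the lifts of the $\gamma_l$. This gives a rational function $\tilde f$ on $\cX_\kappa$ that agrees with $\Ta_y(f)$ on $\mathcal B$ to any prescribed standard order. For a quasi-monomial valuation $u$ over $\cX_\kappa$, define
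$$\Psi(u):=u(\tilde f)+a(u,\cX_\kappa,B+\Div t)-u(\psi+N')-s\,u(\mathfrak j)+\big(v(G+N')+c_1\big)u(t).$$

\noindent\textbf{Step 2}. In this step we choose $c_1$ and $N$ so that $\Psi(\xi)<0$ and $\Psi>0$ on the boundary of $\mathcal B$.

\smallskip

By \eqref{eq: derivations}, \eqref{eq: tube} and Lemma \ref{lem: divisors}, there are standard $c_2,c_3>0$, independent of $\rho$ and $N$, such that
\begin{align*}
\Psi(u)&\ge c_2\,u(\Sigma)-\beta(u)+c_1-c_3,\\
\Psi(\xi)&\le(d-e)\rho-(d+2)\rho+c_1+c_3 .
\end{align*}
The first inequality holds at all points of $\mathcal B$ with quasi-monomial image. On $\{u(y)=\rho_0\}$, the function $\beta$ has an upper bound independent of $\rho$. Fix a standard $c_1$ making $\Psi$ positive there. For large $\rho$ we have $\Psi(\xi)\le-2\rho+c_1+c_3<0$. Finally, choose $N$ so large that $\Psi>0$ on $\{u(\Sigma)=N\}$.

\medskip

\noindent\textbf{Step 3}. In this step we apply the vanishing theorem.

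\smallskip

Take a log resolution $\mathcal Q\to\cX_\kappa$ of all the data, on which $v$ and the image of $\xi$ are divisors. Let $\mathcal L$ be the sheaf of rational functions $h$ such that $\ord_P(h/\tilde f)+\Psi(\ord_P)>0$ for all prime divisors $P$. It has the form $K_{\mathcal Q}+\lceil\text{nef}\rceil$ over the affine base, so $H^1(\mathcal L)=0$. As a rational section of $\mathcal L$, the function $\tilde f$ has a pole along $P$ exactly when $\Psi(\ord_P)\le0$.

Embed the dual complex of $\mathcal Q$, normalized by $u(t)=1$, in $X_\Ff^{\mathrm{an}}$. The image of $\mathcal B$ is compact, and the image of its interior is open. By Step 2, this image cuts out an open and closed subset of $\{\Psi\le0\}$. Let $Q$ be the part of the polar divisor of $\tilde f$ whose components lie over $t=0$ and belong to this subset.

If $Q$ meets another polar component, the edge joining them lies in $\{\Psi\le0\}$, hence in the image of $\mathcal B$. A component over $t=0$ then belongs to $Q$. Any other component would have its center at a point where $X$ is smooth, $\tilde f$ is a unit, and all the other data are trivial. It would then not be a pole. So $Q$ is disjoint from the rest of the polar divisor.

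Therefore $\tilde f$ defines a section of $\mathcal L(Q)|_Q$, which lifts to $h\in H^0(\mathcal L(Q))$. Near $Q$, the difference $h-\tilde f$ is a section of $\mathcal L$. Hence
\begin{equation}\label{eq: approx}
\xi(h-\Ta_yf)\ge2\rho-c_4,
\end{equation}
with $c_4$ independent of $\rho$.

\medskip

\noindent\textbf{Step 4}. In this step we read off the conclusions.

\smallskip

The conditions along the divisors of $X_\kappa\times\mathbb G_m$ show that $h\in R\otimes\kappa[t^{\pm1}]$ and that $h$ vanishes along $N'$. The condition along $\ord_t$ gives
$$\ord_th\ge-\Big(\sum r_jk_j+sk_*\Big)M-v(G+N')-O(1),$$
where in case (1) the $k_j$ are any standard numbers with $\bar{\mathfrak i}_j$ generated by $\bar S_{k_j}$-elements lifted in the same degree. Also $v(h)\ge-O(1)$. This follows from the condition along $v$ if $v$ is not a component of $Q$, and from comparison with $\tilde f$ if it is.

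Since $M$ is unlimited, a standard power of $t$ times $h$ is an internal $\kappa$-linear combination of elements of $S_{kM}$ vanishing along $N'$. Here $k$ is independent of $\rho$, and in case (2) it is the given number. The shadows of such elements span a finite-dimensional subspace of $\Kk(Z)$, and the restriction of $h$ to $y=0$ lies in it up to a negligible term. By \eqref{eq: approx}, $f$ is in the closure of this subspace for $\ord_{F_0}$. So $f$ is in the subspace, which proves (1) and (2).

Suppose that $e=0$. Then there are no divisors over $Z$, so we may take $\psi=0$, $N'=0$, any standard $k>0$, and $f=z_j\in\Kk$. Here $\Ta_y(z_j)=z_j+y_j$. By \eqref{eq: approx}, the linear term of $h$ in $y$ is $y_j$ modulo $t^{\rho-c_4}$. So the shadows of the gradients of $S_{kM}$ span $\Kk^d$ for every standard $k>0$. This contradicts Proposition \ref{prop: small}.
\end{proof}

\section{Boundedness of divisors computing minimal log discrepancies}\label{sec: bounded}

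\begin{proof}[Proof of Theorem \ref{thm: seshadri}]
\textbf{Step 1}. In this step we fix a model and derive two consequences of Proposition \ref{prop: extension}.

\smallskip

Fix a standard $k$ with $kM\ge M_1$. Choose a model on which $V_k$ generates an invertible sheaf $\Oo_Z(L_k)$. The divisor $L_k$ is effective and supported on $\Sigma$. Let $W$ be the sum of the components of $\Sigma$ with coefficient $1$ in $\bar\Delta$. Let $P$ be the sum of the other components of $\Sigma$ that either have negative coefficient in $\bar\Delta$ or lie in $\Supp L_k$.

Put $\beta_j=\st(B_j)_Z$, and fix an integer $c\geq 2+\sum_j\|\beta_j\|$, where $\|\cdot\|$ is the largest absolute value of a coefficient. Let $H'$ be a sufficiently ample divisor on $Z$, and let $H\ge H'$ be sufficiently ample compared with $H'$ and $cW$.

Put $V=\bigcup_j V_j$. Its fraction field is $\Kk(Z)$. So there are $s\neq 0$ and $k_0$ with $s\cdot H^0(H+cW)\subset V_{k_0}$. Put
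$$G_0:=\Div s-H,\qquad G_*:=G_0-cW .$$

We regard divisors and ideal sheaves as functions on the prime divisors over $Z$. Call such a function \emph{admissible} if it is at least $\psi(\cdot)$ for some weight $\psi$. Admissible functions form a convex cone containing $G_*$, $G_0$, $-L_k$ and the $\beta_j$. Call a function $G$ \emph{good} if $G-G_*$ is at least a divisor supported on $\Sigma$ with positive coefficients along $W$. Since $(Z,\bar\Delta|_Z)$ is log smooth and sub-lc, a good $G$ satisfies
\begin{equation}\label{eq: good}
\alpha+\epsilon(G-G_*)>0\qquad\text{for }0<\epsilon\ll1 .
\end{equation}
This has two consequences.
\begin{enumerate}
\item[(a)] If $G$ is good and admissible, and $\Div f\ge G$, then $f\in V$.
\item[(b)] If $f\in V$ and $\Div f$ is good, then $f\in V_{k_0+1}$.
\end{enumerate}
For (a), apply Proposition \ref{prop: extension}(1) with a weight below $(1-\epsilon)G+\epsilon G_*$. For (b), take $\epsilon$ as in \eqref{eq: good} for $G=\Div f$. If $f\in V_\lambda$, apply Proposition \ref{prop: extension}(2) to ideals whose shadows span $V_\lambda$ and $V_{k_0}$, with exponents $1-\epsilon$ and $\epsilon$. The infimum $\lambda_0$ of all such $\lambda$ then satisfies $\lambda_0\le(1-\epsilon)\lambda_0+\epsilon k_0$, so $\lambda_0\le k_0$.

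\medskip

\noindent\textbf{Step 2}. In this step we show that $N_\sigma(P)=P$.

\smallskip

Let $0\ne f\in H^0(mP+H')$ and put $C=\Div f+mP+H'$. For $0\le j\le m$, the sheaf
$$\mathcal G_j:=\mathcal J\big(Z,\tfrac jmC\big)\otimes\Oo_Z(jP+H)$$
is globally generated, by Nadel vanishing and Castelnuovo--Mumford regularity. Let $G_j$ be the order function of the fractional ideal $s\mathcal G_j$. Then $G_j\ge G_0-jP$ and $G_{j+1}\ge G_j-P$.

We show by induction that $sH^0(\mathcal G_j)\subset V$, so that $G_j$ is admissible. This holds for $j=0$. The coefficients of $\bar\Delta|_Z+P-L_k$ are at most $1$, and less than $1$ off $W$. So for small $\epsilon$,
$$G_{j+1}+\alpha-\big((1-\epsilon)G_j+\epsilon G_*-L_k\big)\ \ge\ \alpha-P+L_k+\epsilon(cW-jP)\ >\ 0 .$$
Proposition \ref{prop: extension}(1) gives the induction step.

Now $f\in H^0(\mathcal G_m)$, so $sf\in V$. By (b), $sf\in V_{k_0+1}$. Thus $h^0(mP+H')$ is bounded. By \cite[V.1.11, V.1.12]{Nak04}, the positive part of $P$ is numerically trivial. Being effective, it is zero.

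\medskip

\noindent\textbf{Step 3}. In this step we contract $P$ and all vertical divisors other than $F_0$.

\smallskip

Let $\bar b=\st(1-a)$. By Lemma \ref{lem: discrepancy}, all vertical coefficients of $\bar\Delta-\bar b\cZ_0$ are non-positive, and that of $F_0$ is zero. Raise the coefficients along $P$ and along the other vertical components strictly, to values in $(0,1)$. We get a log smooth lc pair $(\cZ,\Delta^+)$ with $K_\cZ+\Delta^+\equiv C^+$, where $C^+\ge0$ is supported exactly on those divisors.

Let $A$ be ample and $\epsilon>0$ small. Then $\Delta^++\epsilon A$ is equivalent to a big klt boundary, which we may take rational by perturbing $A$. Its minimal model program over $\kappa[[t]]$ ends with a $\Qq$-factorial klt model $\cZ'$, by \cite{BCHM10,LM22}. Only components of $C^+$ are contracted. By Step 2, all of $P$ is contracted when $\epsilon$ is small.

Let $\epsilon\to0$ along a sequence for which the same divisors are contracted. The image of $C^+$ on $\cZ'$ is then vertical, omits $F_0$, and is a limit of movable classes. If it were nonzero, its restriction to a suitable component would be numerically the negative of a nonzero effective divisor. So it is zero.

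Thus the special fiber of $\cZ'$ is the reduced Cartier divisor $F_0$. By the negativity lemma, $(\cZ,\Delta)$ is crepant to its image $(\cZ',\Delta')$. We have $\st\Delta'\ge0$, no component of $W$ is contracted, and every horizontal pole of an element of $V_k$ on $\cZ'$ is a component of $W$.

\medskip

\noindent\textbf{Step 4}. In this step we use the minimality of $a$ along $W\cap F_0$.

\smallskip

Put $\Phi=(\bar\Delta-\Delta)|_Z$. It is numerically trivial and has infinitesimal coefficients. Let $W_1$ be a component of $W$, and let $\Phi_1$ be its coefficient in $\Phi$. Let $\zeta$ be a generic point of $W_1\cap F_0$ on $\cZ'$. It has codimension two.

On a log resolution over $\zeta$, let $F$ be a vertical component meeting the strict transform of $W_1$. Then $a(F,\cZ',W_1)=1-\mathrm{df}$, where $\mathrm{df}\ge0$ is the coefficient of the different. Put $h=\ord_Ft\ge1$. Apply Lemma \ref{lem: discrepancy} to the monomial valuation with weight $1$ on $F$ and weight $n$ on $W_1$. For every standard $n\ge0$, we obtain
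\begin{equation}\label{eq: key}
(n+\ord_FW_1)\,\Phi_1\ \ge\ \mathrm{df}+(1-a)(h-1)+\ord_F\Delta'',
\end{equation}
where $\Delta''$ is the part of $\Delta'$ not supported on $W_1\cup F_0$. The right side is at least $-O(\|\Phi\|)$, with a constant independent of $n$. So if $\Phi\ne0$, the divisor
$$\vartheta:=\st(\Phi/\|\Phi\|)$$
has non-negative coefficients along $W$.

\medskip

\noindent\textbf{Step 5}. In this step we show that $\Phi=0$.

\smallskip

Suppose not. Consider the classes $\st(G_Z\bmod\Zz)$, where $G$ ranges over the internal integer combinations of $\Ram$ and the $B_j$. They form a subgroup $\mathbb T$ of the torus of divisors on $\Sigma$ modulo integral ones. It is closed, being the standard part of an internal set.

If a character $\chi$ vanishes on $\mathbb T$, then every internal multiple of $\chi(G_Z)$ is infinitesimally close to an integer. So $\chi(G_Z)$ is an integer. Hence $\Ram_Z-\st\Ram_Z$ and the $(B_j)_Z-\beta_j$ satisfy the linear equations of $\operatorname{Lie}\mathbb T$. Now
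$$\Phi=-(\Ram_Z-\st\Ram_Z)-\sum b_j\big((B_j)_Z-\beta_j\big)+\sum(\st b_j-b_j)\beta_j,$$
and $\st b_j\ge b_j$. Since a polyhedral cone is closed, we can write
$$\vartheta=\vartheta_0+\sum c_j\beta_j,\qquad\vartheta_0\in\operatorname{Lie}\mathbb T,\quad c_j\ge0 .$$
For standard $r\ge0$, put
$$G(r):=G_0+r\vartheta_0+\sum\lfloor rc_j\rfloor\beta_j .$$
This divisor is numerically equivalent to $-H$, its class lies in $\mathbb T$, and it differs from $G_0+r\vartheta$ by a bounded amount. By Step 4 and the choice of $c$, the coefficients of $G(r)-G_*$ along $W$ are at least $2$.

We claim that $G(r)$ is admissible. Adding some $\beta_j$ preserves admissibility. So it suffices to pass from an admissible $G$ on this path to $G'=G+\eta\vartheta_0$, with $\eta>0$ uniform on bounded ranges of $r$.

By Lemmas \ref{lem: jets} and \ref{lem: divisors}, there is an effective bounded Weil divisor $N'$ such that $H_1:=-G'-\st N'_Z$ is integral. It is numerically equivalent to $H$, hence base point free. For $f\in H^0(H_1)$,
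$$\Div f+\alpha-\st N'_Z-\big((1-\epsilon)G+\epsilon G_*\big)\ \ge\ \alpha+\epsilon(G-G_*)+\eta\vartheta_0 .$$
The right side is positive for $0<\eta\ll\epsilon\ll1$, uniformly on bounded ranges. By Proposition \ref{prop: extension}(1), $H^0(H_1)$ lies in the span of the shadows of finitely many elements of $S$ vanishing along $N'$. Let $\mathfrak i$ be the ideal that they generate. Then $-N'+\mathfrak i$ is a weight, and it is at most $G'$. This proves the claim.

The divisor $\vartheta$ is nonzero and numerically trivial, so it has a negative coefficient. The system $|-\lceil G(r)\rceil|$ is base point free. By (a) and (b), its sections lie in $V_{k_0+1}$. Their pole orders along a negative component of $\vartheta$ tend to infinity with $r$. This is impossible in a finite-dimensional space.

\medskip

\noindent\textbf{Step 6}. In this step we contradict the choice of $v$.

\smallskip

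Since $\Phi=0$, we have $\Delta''\ge0$. As $a<1$, inequality \eqref{eq: key} gives $\mathrm{df}=0$, $h=1$ and $\zeta\notin\Supp\Delta''$. By \cite[16.6]{Kol92}, $\cZ'$ is regular at $\zeta$, and $W_1$ and $F_0$ meet transversally there.

Let $F_\zeta$ be the exceptional divisor of the blow-up of $\zeta$. Its log discrepancy is $a$. By Lemma \ref{lem: discrepancy}, the valuation $w_\zeta:=w_{F_\zeta}$ belongs to $\mathcal V$. Let $\mathcal W$ be the set of all these valuations.

Let $0\neq f\in R$ satisfy $v(f)\le kM$, and let $\phi\in V_k$ be the shadow of $f/t^{v(f)}$. It has order zero along $F_0$, and its poles on $\cZ'$ lie in $W$. At $\zeta$, it is a power of an equation of $W_1$ times a regular function. Hence
\begin{equation}\label{eq: last}
w_\zeta(f)-v(f)=\ord_{F_\zeta}\phi\le\ord_\zeta(\phi|_{F_0}).
\end{equation}
On the normalization of $F_0$, the function $\phi|_{F_0}$ can have poles only at the points $\zeta$.

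Since $e\ge1$, the function $z_1$ is non-constant on $F_0$, so it has a pole. By \eqref{eq: last}, $w_\zeta(f_1)<v(f_1)$ for some $\zeta$. Lemma \ref{lem: choice}, applied to $f_1$ and $g_1$, gives $f'$ with $v(f')\le kM$ such that $w_\zeta(f')\ge v(f')$ for all $\zeta$, strictly for one of them. By \eqref{eq: last}, the corresponding nonzero function on the normalization of $F_0$ has a zero and no pole. This is impossible, because $F_0$ is projective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $\pi:X'\to X$ be a $\Qq$-factorial dlt modification of $(X,0)$, with $K_{X'}+S'=\pi^*K_X$. The divisor $\pi^*B$ has no exceptional component, since $(X,B)$ is lc. So the crepant boundary $S'+\pi^*B$ has coefficients in $\Gamma\cup\{1\}$, and $a(E,X)\le a(E,X')$ for every $E$. If $X$ is $\epsilon$-lc, then $\pi$ is small and $X'$ is $\epsilon$-lc.

Let $C$ be the center on $X'$ of a divisor computing the mld. If $C$ is a divisor, we take $E=C$. Otherwise, choose a map from a neighborhood of its generic point to $\mathbb A^{\dim C}$ that is generically finite on $C$. Pass to the geometric generic fiber, whose ground field is isomorphic to $\Cc$, and to a closed point over $C$. Divisors centered at this point give divisors over $X'$ with center $C$ and the same log discrepancies. After shrinking, we are in Setting \ref{setting}, in dimension at most $d$.

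Let $v=\ord_E$ and $Y\to X$ be as in Section \ref{sec: functions}. The pair $(Y,(1-a)E)$ is lc. So $(Y,\delta E)$ is lc with $\delta=\min\{\epsilon,\frac12\}$ in case (1), and also in case (2) when $a\le\frac12$.

In case (2) with $a>\frac12$, put $C_Y=\max\{0,1-a(E,X)\}E$. Then $(Y,C_Y)$ is $\min\{\epsilon,\frac12\}$-lc, $Y$ is of Fano type over $X$, and $-(K_Y+C_Y)$ is nef over $X$. The pullback of a Cartier divisor through $x$ contains $E$. So Theorem \ref{thm: cartier} gives a uniform $\delta>0$ with $(Y,\delta E)$ lc.

In each case, Theorem \ref{thm: seshadri} bounds $M$, and Lemma \ref{lem: jets} gives $a(E,X)\le(d+2)M$.
\end{proof}

\section{Ascending chain conditions}\label{sec: acc}

Finite sums of elements of a DCC set of non-negative numbers again form a DCC set. So Theorem \ref{thm: main} applies to boundaries $\sum b_jB_j$ in which the $B_j$ are not prime. We may assume that $\Gamma$ has a positive element, and we let $\gamma$ be the least one.

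\begin{proof}[Proof of Theorem \ref{thm: adic}]
Let $l_0$ be the bound in Theorem \ref{thm: main}, and take $l>l_0/\gamma$. Suppose that the first mld is at most $1-\epsilon$, and let $E$ compute it with $a(E,X)\le l_0$. If $b_j>0$, then $\ord_Ef_j\le l_0/\gamma<l$, so $\ord_Ef_j'=\ord_Ef_j$. Hence the second mld is at most the first. Exchanging the two pairs gives equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: acc mld}]
Suppose that $a_i=\mld(X_i\ni x_i,\sum_jb_{ij}B_{ij})$ is a strictly increasing sequence in $[0,1]$. We discard the zero coefficients and the divisors not passing through $x_i$. Then $\sum_jb_{ij}\le d$. After passing to a subsequence, the number of terms is constant, and $b_{ij}$ is non-decreasing in $i$ with limit $\bar b_j$.

Put $\bar B_i=\sum_j\bar b_jB_{ij}$. By the ACC for log canonical thresholds \cite[Theorem 1.1]{HMX14}, applied to one coefficient at a time, $(X_i\ni x_i,\bar B_i)$ is lc for large $i$. Its mld is at most $a_i<1$. By Theorem \ref{thm: nakamura}, we may assume that this mld is a constant $\bar a$. Then $\bar a\le a_1<1$.

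By Theorem \ref{thm: main}(1), $\bar a$ is computed by divisors $E_i$ with $a(E_i,X_i)\le l$. So $\ord_{E_i}B_{ij}\le l/\gamma$, and
$$a_i\le\bar a+\frac l\gamma\sum_j(\bar b_j-b_{ij}).$$
The right side tends to $\bar a\le a_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: acc ct}]
We argue as in \cite{BS10}. Suppose that the thresholds $c_i$ form a strictly increasing sequence, and put $a=1$ in the case of canonical thresholds. By \cite[Theorem 1.1]{HMX14}, we may assume that each $c_i$ is smaller than the corresponding log canonical threshold. In particular $a>0$.

The mld is continuous in the coefficient of $D_i$ on the lc range. So we can choose $c_i'\in(c_i,c_{i+1})$ such that $(X_i,B_i+c_i'D_i)$ is lc and has mld in $(a-\frac1i,a)$ at some point. If that point is not closed, we pass to a geometric generic fiber as in the proof of Theorem \ref{thm: main}. This preserves the Cartier conditions.

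The set $\Gamma\cup\{c_i'\}$ satisfies the DCC. A subsequence of these mlds is strictly increasing and has constant dimension. This contradicts Theorem \ref{thm: acc mld}.
\end{proof}

\end{document}
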